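\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{example}[thm]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mul}{Mul}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\El}{El}
\DeclareMathOperator{\Lie}{Lie}
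\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator{\inp}{in}
\DeclareMathOperator{\bin}{bin}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\red}{\mathrm{red}}

\title{The Stable Automorphisms of the Little Disks Operads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Boardman--Vogt tensor product of reduced $\infty$-operads behaves like a join, so that tensoring with $\E_1$ is a suspension and the little disks operads $\E_n$ are spheres. We compute the stable self-equivalences of these spheres. Let $\E_n^{\le k}$ be the truncation of $\E_n$ to arities at most $k$. We prove that if $k\ge2$ is not a prime power, then the action on binary operations $\Aut(\E_n^{\le k})\to\Aut(S^{n-1})$ is $(n-2k)$-connected. It follows that $\lim_k\colim_nB\Aut(\E_n^{\le k})$ is the classifying space $BG$ of stable spherical fibrations.
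\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Overview.}
The Eckmann--Hilton argument turns two interchanging unital operations $\mu$ and $\nu$ into a path from $\mu$ to $\nu$. Let $\cP$ and $\cQ$ be \emph{reduced} $\infty$-operads, that is, one-colored $\infty$-operads whose spaces of nullary and unary operations are contractible. The Eckmann--Hilton paths then assemble into a map
\[
\cP(2)\star\cQ(2)\to(\cP\otimes\cQ)(2)
\]
from the join to the binary operations of the Boardman--Vogt tensor product. Fiedorowicz and Vogt analyzed these binary operations for strict operads \cite{FV15}. Schlank and Yanovski \cite{SY19} proved that in every arity the tensor product obeys the connectivity estimate of a join, and they drew attention to the analogy between the two constructions.

Together with the additivity theorem $\E_m\otimes\E_n\simeq\E_{m+n}$ of Dunn and Lurie \cite{Dun88,HA}, the analogy suggests a dictionary. Tensoring with $\E_1$ is suspension, and the little disks operad $\E_n$ corresponds to the sphere $\E_n(2)\simeq S^{n-1}$. Once suspension is known to raise connectivity, the next question is the one with which stable homotopy theory begins: what are the stable self-equivalences of the spheres?

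The group $\Aut(\E_n)$ has been much studied for other reasons. Horel proved that $\Aut(\E_2)\simeq O(2)$, and that profinite completion of $\E_2$ leads to the Grothendieck--Teichm\"uller group \cite{Hor17}. Fresse, Turchin and Willwacher expressed the automorphisms of the rationalization of $\E_n$ in terms of graph homology \cite{FTW17}. The homeomorphism group $\Top(n)$ of $\R^n$ acts on $\E_n$ \cite{BW18,KK24b}, which gives maps
\[
O(n)\to\Top(n)\to\Aut(\E_n)\to G(n):=\Aut(S^{n-1}).
\]
The middle map governs embedding calculus in codimension zero, and Krannich and Kupers showed that it is not an equivalence in high dimensions \cite{KK24a}. One would like to know where $\Aut(\E_n)$ lies between $\Top(n)$ and $G(n)$. Over the real numbers, Khoroshkin and Willwacher found that the action of $SO(n)$ on $\E_n$ detects only the Euler class or the top Pontryagin class \cite{KW17}. Integrally, G\"oppl and Weiss \cite{GW} described the layers of the tower formed by the truncations $\E_n^{\le k}$, which remember the operations of arity at most $k$. We are not aware of an earlier integral computation of the stages of this tower for $n,k\ge3$.

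A reduced operad is the colimit of its arity skeleta. As for infinite complexes, we therefore define stable self-equivalences by stabilizing each skeleton and then passing to the limit. Let $G=\colim_nG(n)$, so that $\pi_0G=\{\pm1\}$ and $\pi_iG$ is the stable stem $\pi_i^s$ for $i>0$.

\begin{thm}\label{thm:intro-stable}
Passing to binary operations induces an equivalence
\[
\lim_k\,\colim_n\,B\Aut(\E_n^{\le k})\simeq BG,
\]
where the colimit is taken along $-\otimes\E_1$. More precisely, the map $\colim_nB\Aut(\E_n^{\le k})\to BG$ is an equivalence for every $k\ge2$ that is not a prime power.
\end{thm}

Thus the operadic spheres have the same stable symmetries as the ordinary ones, and the orthogonal group acts on them through the $J$-homomorphism. We deduce this from a statement for fixed $n$.

\begin{thm}\label{thm:intro-range}
Let $k\ge2$ and $n>2k$.
\begin{enumerate}
\item The restriction map $B\Aut(\E_n^{\le k+1})\to B\Aut(\E_n^{\le k})$ factors through a connected space $B_{n,k}$ for which the composite $B_{n,k}\to B\Aut(\E_n^{\le k})\to BG(n)$ is $(n-2k+1)$-connected.
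\item If $k$ is not a prime power, then $B\Aut(\E_n^{\le k})\to BG(n)$ is itself $(n-2k+1)$-connected. In particular,
\[
\pi_0\Aut(\E_n^{\le k})\cong\{\pm1\},\qquad \pi_i\Aut(\E_n^{\le k})\cong\pi_i^s\quad\text{for }0<i<n-2k.
\]
\end{enumerate}
\end{thm}

Part (1) holds for every $k$. It implies that two vector bundles of large rank have equivalent bundles of $k$-truncated little disks operads exactly when their sphere bundles are fiber homotopy equivalent. It also implies that every spherical fibration of large rank carries such a bundle of operads. For $k=2$ it recovers the Kahn--Priddy theorem at the prime $2$. Part (2) identifies the homotopy groups of $\Aut(\E_n^{\le k})/\Top(n)$, in a range, with the surgery obstruction groups of $\Z$.

Some dependence of the range on $k$ is unavoidable, because the loop graphs of \cite{FTW17} give rational classes for the untruncated operad in every fourth degree below $n$. We do not determine $\colim_nB\Aut(\E_n)$, in which the limit and colimit of Theorem~\ref{thm:intro-stable} are taken in the other order.

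\paragraph{Outline of the proof.}
The layers of the G\"oppl--Weiss tower do not become highly connected as $n$ grows, so we have to show that they cancel one another. We do this by playing two descriptions of the complement of a configuration against each other.

The complement of $j$ little disks is a cospan from $j$ copies of $S^{n-1}$ to $S^{n-1}$. Taking complements defines a map $\kappa$ from $\E_n$ to an operad $\cK$ whose colors are spaces and whose operations are cospans. We let $B_{n,k}$ be the moduli space of pairs $(\cP,\,\cP\to\cK^{\le k})$ that are equivalent to $(\E_n^{\le k},\kappa)$.

On the one hand, the complement is the fiber of $\E_n(j+1)\to\E_n(j)$. The map $\kappa$ can therefore be reconstructed from the operad alone, at the cost of one arity. This is a truncated version of To\"en's brane action \cite{Toe13,MR18}, and it gives the map $B\Aut(\E_n^{\le k+1})\to B_{n,k}$.

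On the other hand, $\kappa$ factors through the reduced endomorphism operad of $S^{n-1}$ in $\cK$, in the sense of \cite{SY19}. This operad depends only on the homotopy type of the sphere. A computation with Whitehead products shows that it approximates $\E_n$ so closely that the automorphisms of $\E_n^{\le k}$ over it form a highly connected group. This group is the fiber of $\Omega B_{n,k}\to G(n)$, and part (1) follows.

The computation is an instance of the comparison between smooth and Poincar\'e embeddings due to Goodwillie and Klein \cite{GK08,GK15}, although we prove it directly. For results on the homotopy invariance of configuration spaces without their operad structure, see \cite{AK04,Mal22,Conf26}. The algebra behind the computation is Drinfeld's action of infinitesimal braids on a free Lie algebra \cite{Dri91} and the tree representation of Robinson and Whitehouse \cite{RW96}.

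The same computation shows that the $j$-th layer is controlled by the homology of $\Sigma_j$ and $\Sigma_{j-1}$ with coefficients in their Lie representations. By a theorem of Arone and Mahowald \cite{AM99}, this homology is concentrated at prime powers. Combining this with part (1) gives part (2).

\paragraph{Organization.}
Section 2 collects what we need about truncated operads and constructs the stabilization maps. Section 3 defines $\cK$ and gives the two descriptions of $\kappa$. Section 4 contains the homotopy-theoretic computations. Section 5 proves the two theorems and gives applications to bundles of operads.

\paragraph{Conventions.}
\begin{enumerate}
\item We write $\cS$ for the $\infty$-category of small spaces. Limits, colimits and fibers are homotopical unless a point-set model is specified. ``Operad'' means $\infty$-operad, not necessarily small.
\item A map is $c$-connected if its fibers are $(c-1)$-connected, where $(-1)$-connected means non-empty. This is the classical convention, and it differs by one from that of \cite{SY19}.
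\item For a reduced operad $\cP$ and a finite set $U$, we write $\cP(U)$ for the space of operations with inputs indexed by $U$. For $V\subseteq U$, inserting the constant gives a \emph{forgetful map} $\cP(U)\to\cP(V)$.
\item We model $\E_n(U)$ by the space of $U$-tuples of maps $D^n\to D^n$ of the form $z\mapsto\lambda z+c$, with $\lambda>0$, whose images have disjoint interiors. In Lemma~\ref{lem:join} we use the equivalent operad of little cubes.
\item We set $\pi_t^s=0$ for $t<0$. We use freely that $BG(n)\to BG$ is $(n-1)$-connected.
\end{enumerate}

\section{Truncated $\infty$-Operads}

In 2.1 we recall the description of unital operads by closed trees. In 2.2 we set up the obstruction theory for maps out of $\E_n$. In 2.3 we show that tensoring with $\E_1$ is defined on truncated operads and that it suspends the binary operations of $\E_n$.

\subsection{Closed Trees}

A \emph{closed tree} is a finite poset $T$ with a least element, the \emph{root}, such that each subset $T_{\le e}$ is linearly ordered. Its elements are called \emph{edges}. The \emph{inputs} of an edge $e$ are the minimal elements of $T_{>e}$, and we denote their set by $\inp(e)$. A morphism of closed trees is an order-preserving map that takes incomparable edges to incomparable edges. We write $\Omega^c$ for the resulting category, and $\Omega^c_{\le k}$ for the full subcategory of trees in which each edge has at most $k$ inputs. The \emph{corolla} $T_U$ consists of a root and a set $U$ of inputs of the root.

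A presheaf $\cP$ on $\Omega^c$ or $\Omega^c_{\le k}$ is \emph{Segal} if $\cP(T)$ is the iterated fiber product of the spaces $\cP(T_{\inp(e)})$ over the values of $\cP$ on single edges. It is \emph{complete} if its restriction to linear trees is a complete Segal space. A \emph{$k$-truncated unital operad} is a complete Segal presheaf on $\Omega^c_{\le k}$. In this paper the word ``truncated'' always refers to arity.

\begin{thm}[\cite{DL24}]\label{thm:DL}
Unital operads are equivalent to complete Segal presheaves on $\Omega^c$. For $k\ge1$, the restriction functor $\cO\mapsto\cO^{\le k}$ to $k$-truncated unital operads has a fully faithful left adjoint $L_k$ and a fully faithful right adjoint $R_k$. A unital operad $\cO$ lies in the essential image of $R_k$ if and only if all the maps
\[
\Mul_\cO\bigl((X_u)_{u\in U};Y\bigr)\to\lim_{V\subseteq U,\ |V|\le k}\Mul_\cO\bigl((X_u)_{u\in V};Y\bigr)
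\]
are equivalences.
\end{thm}

An operad, truncated or not, is reduced when its values on linear trees are contractible. In that case $\cP(T_U)=\cP(U)$ and $\cP(T)\simeq\prod_e\cP(\inp(e))$.

\begin{prop}[{\cite[Proposition 2.2.9 and Lemma 2.2.11]{SY19}}]\label{prop:end}
For a color $Y$ of a unital operad $\cO$, there is a reduced operad $\End_\cO^\red(Y)$ with the following property. For reduced $\cP$, maps $\cP\to\End_\cO^\red(Y)$ are the same as maps $\cP\to\cO$ together with an identification of the image of the color with $Y$. There is a fiber sequence
\[
\End_\cO^\red(Y)(U)\to\Mul_\cO\bigl((Y)_{u\in U};Y\bigr)\to\prod_{u\in U}\Mul_\cO(Y;Y),
\]
compatible with the forgetful maps.
\end{prop}

Since $L_k$ preserves reduced operads, the truncation $\End_\cO^\red(Y)^{\le k}$ has the same universal property among reduced $k$-truncated operads mapping to $\cO^{\le k}$.

\subsection{Obstruction Theory}

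For a finite set $J$, a \emph{$J$-cube} is a contravariant functor $X$ from the poset of subsets of $J$ to spaces. We put $MX=\lim_{U\subsetneq J}X(U)$. Given a base point of $X(J)$, the \emph{total fiber} $\tfib X$ is the fiber of $X(J)\to MX$. We call $X$ \emph{split} if for each $r\in J$ the map of $(J\setminus r)$-cubes $X(U\sqcup r)\to X(U)$ has a section.

\begin{lem}\label{lem:split}
Let $X$ be a split $J$-cube of connected spaces. Then $MX$ and $\tfib X$ are connected, and $\pi_m\tfib X$ maps isomorphically onto
\[
\bigcap_{r\in J}\ker\bigl(\pi_mX(J)\to\pi_mX(J\setminus r)\bigr).
\]
\end{lem}

\begin{proof}
We use induction on $|J|$, the case $J=\varnothing$ being trivial. Choose $r\in J$ and view $X$ as a map $X'\to X''$ of $(J\setminus r)$-cubes. Both of these cubes are split. The space $MX$ is the pullback of $MX'\to MX''\leftarrow X(J\setminus r)$. The three spaces are connected and the first map has a section, so $MX$ is connected. As $X(J)$ is connected, we may take the base point in the image of the section. Then $\tfib X\to\tfib X'\to\tfib X''$ is a fiber sequence with a section, and the remaining claims follow from the inductive hypothesis.
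\end{proof}

Let $\cP$ be a reduced operad with connected operation spaces, and let $J=\{1,\dots,j\}$. The $J$-cube $U\mapsto\cP(U)$ is split. Indeed, choose a binary operation $\mu$. Substitution into the first input of $\mu$ is a map of cubes $\cP(U)\to\cP(U\sqcup r)$, and it is a section because $\cP(1)$ is contractible. We write $M_j\cP$ for the limit of the punctured cube and $\Phi_j\cP$ for the total fiber.

Fix $n$, and put $\Map_j(\cQ)=\Map(\E_n^{\le j},\cQ^{\le j})$ for a reduced operad $\cQ$. This space is contractible for $j=1$. For $j\ge2$, let $\FM_n(j)\simeq\E_n(j)$ be the Fulton--MacPherson compactification of the space of configurations of $j$ points in $\R^n$ modulo translation and scaling. It is a compact manifold with corners, of dimension
\[
d_j=n(j-1)-1,
\]
on which $\Sigma_j$ acts freely. We denote the quotient by $F_j$.

\begin{thm}[{\cite[Section 3]{GW}}]\label{thm:GW}
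For $j\ge2$, a point of $\Map_{j-1}(\cQ)$ determines a square of $\Sigma_j$-spaces
\[
\xymatrix{\partial\FM_n(j)\ar[r]\ar[d]&\cQ(j)\ar[d]\\ \FM_n(j)\ar[r]\ar@{-->}[ur]&M_j\cQ.}
\]
The fiber of $\Map_j(\cQ)\to\Map_{j-1}(\cQ)$ over this point is the space of equivariant lifts, naturally in $\cQ$.
\end{thm}

Now let $u\colon\cQ\to\cQ'$ be a map of reduced operads with connected operation spaces. Let $\Phi_j(u)$ be the fiber of $\Phi_j\cQ\to\Phi_j\cQ'$, and consider the map
\[
g_j(u)\colon\Map_j(\cQ)\to\Map_j(\cQ')\times_{\Map_{j-1}(\cQ')}\Map_{j-1}(\cQ).
\]

\begin{cor}\label{cor:gap}
Each fiber of $g_j(u)$ is a space of sections, prescribed over $\partial F_j$, of a fibration over $F_j$ with fiber $\Phi_j(u)$. In particular, if $\Phi_j\cQ\to\Phi_j\cQ'$ is $c$-connected, then $g_j(u)$ is $(c-d_j)$-connected.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:GW}, a fiber of $g_j(u)$ is a space of equivariant lifts of $\partial\FM_n(j)\to\FM_n(j)$ against
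\[
\cQ(j)\to\cQ'(j)\times_{M_j\cQ'}M_j\cQ.
\]
The target is connected by Lemma~\ref{lem:split}, and the fiber of this map is $\Phi_j(u)$. Passing to homotopy orbits gives the first claim. The second follows by induction over the cells of $(F_j,\partial F_j)$.
\end{proof}

\subsection{Stabilization}

\begin{lem}\label{lem:descend}
Let $f$ be a map of unital operads such that $f^{\le k}$ is an equivalence. Then $(f\otimes\cQ)^{\le k}$ is an equivalence for every operad $\cQ$.
\end{lem}

\begin{proof}
A map of unital operads becomes an equivalence after truncation if and only if it induces an equivalence on maps into each $\cO$ in the image of $R_k$. By adjunction, it suffices to show that $\Alg_\cQ(\cO)$ is again in the image of $R_k$. This image is closed under limits, and $\Alg_{(-)}(\cO)$ takes colimits to limits. Operads are generated under colimits by the trivial operad, for which there is nothing to prove, and by the free colored operads on one operation.

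So let $\cQ$ be free on one $m$-ary operation. A color of $\Alg_\cQ(\cO)$ is an operation $\alpha\colon(X_i)_{i\le m}\to Y$ of $\cO$. The space of operations from $(\alpha^u)_{u\in U}$ to $\alpha$ is the pullback of
\begin{equation}\label{eq:interchange}
\prod_{i\le m}\Mul_\cO\bigl((X_i^u)_u;X_i\bigr)\to\Mul_\cO\bigl((X_i^u)_{i,u};Y\bigr)\leftarrow\Mul_\cO\bigl((Y^u)_u;Y\bigr).
\end{equation}
(To see this, embed $\cO$ in its symmetric monoidal envelope, where $\cQ$-algebras form a comma category with the pointwise tensor product.) For $U=\varnothing$ the pullback is contractible, so $\Alg_\cQ(\cO)$ is unital.

It remains to check that each term, as a functor of $U$, is the limit of its values on subsets of size at most $k$. For the outer terms this is the hypothesis on $\cO$. The middle term is a limit over the subsets $I\subseteq\{1,\dots,m\}\times U$ with $|I|\le k$. For each such $I$, the poset of $V\subseteq U$ with $|V|\le k$ and $I\subseteq\{1,\dots,m\}\times V$ has a least element. The claim follows by interchanging the limits over $I$ and $V$.
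\end{proof}

The truncation functors are localizations by Theorem~\ref{thm:DL}. Hence $-\otimes\E_1$ descends to $k$-truncated unital operads, compatibly for all $k$. By additivity \cite[Theorem 5.1.2.2]{HA}, it restricts to \emph{stabilization maps}
\[
B\Aut(\E_n^{\le k})\to B\Aut(\E_{n+1}^{\le k}).
\]
For $k\ge2$, the functor $\cP\mapsto\cP(2)$, with the action of $\Sigma_2$ forgotten, defines a map
\[
\bin\colon B\Aut(\E_n^{\le k})\to BG(n).
\]

\begin{lem}\label{lem:join}
The maps $\bin$ carry stabilization to the map $BG(n)\to BG(n+1)$ given by the join with $S^0$.
\end{lem}

\begin{proof}
Let $\cP$ and $\cQ$ be reduced, so that $\cO=\cP\otimes\cQ$ is reduced as well. By \eqref{eq:interchange}, the map $\cP\to\Alg_\cQ(\cO)$ provides a family of paths
\[
\mu\circ(\nu,\nu)\simeq\nu\circ(\mu,\mu)
\]
in $\cO(\{1,2\}\times\{1,2\})$, indexed by $(\mu,\nu)\in\cP(2)\times\cQ(2)$. Forget the two off-diagonal inputs. Since the spaces of unary operations are contractible, we obtain a family of paths from $\mu$ to $\nu$ in $\cO(2)$. This is a map $\cP(2)\star\cQ(2)\to\cO(2)$, natural in $\cP$.

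By Lemma~\ref{lem:descend}, it is enough to check that this map is an equivalence for $\cP=\E_n$ and $\cQ=\E_1$. The additivity equivalence is induced by the product of little cubes. So the path passes through the pair of cubes $(\mu_1\times\nu_1,\mu_2\times\nu_2)$, and it reaches its two ends by linearly expanding either the $\nu_i$ or the $\mu_i$ to the whole cube. Let $v\in\R^n$ and $w\in\R$ be the differences of the centers in $\mu$ and in $\nu$. Along the path, the difference of the centers moves linearly from $(v,0)$ to $(v,w)$ and then to $(0,w)$. Our map is therefore the standard equivalence $S^{n-1}\star S^0\simeq S^n$.
\end{proof}

\section{The Operad of Complements}

In 3.1 we define the operad $\cK$ and the map $\kappa\colon\E_n\to\cK$. In 3.2 we reconstruct $\kappa^{\le k}$ functorially from $\E_n^{\le k+1}$. The construction is modeled on the brane action of a coherent operad \cite{Toe13,MR18}. We give a separate treatment because we need to keep track of arities.

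\subsection{Regions and Cospans}

Think of the edges of a closed tree as nested disks, the root being the largest. The following poset records the closed regions bounded by these disks.

\begin{defn}
A \emph{region} of a closed tree $T$ is a pair $(A;e)$, where $e$ is an edge and $A\subseteq T_{\ge e}$ is a set of pairwise incomparable edges. Its \emph{arity} is $|A|$. We put $(A;e)\le(A';e')$ if $e'\le e$ and each $a'\in A'$ is either incomparable with $e$ or satisfies $a'\ge a$ for some $a\in A$. The regions form a poset $\Reg(T)$. We write $\Reg_{\le k}(T)$ for the subposet of regions of arity at most $k$.
\end{defn}

Both posets are functorial in $T$. For regions $(A;e)$ and $(B;a)$ with $a\in A$, we have a \emph{gluing square}
\[
\xymatrix{(\{a\};a)\ar[r]\ar[d]&(B;a)\ar[d]\\ (A;e)\ar[r]&((A\setminus a)\cup B;e).}
\]

\begin{defn}
Let $\cK(T)$ be the space of functors $C\colon\Reg(T)\to\cS$ that take gluing squares to pushouts and for which $C(\varnothing;e)$ is contractible for every edge $e$.
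\end{defn}

\begin{lem}\label{lem:K}
The presheaf $\cK$ is a unital operad. Its colors are spaces, and an operation from $(Y_u)_{u\in U}$ to $Y$ is a cospan
\[
\coprod_{u\in U}Y_u\to C\leftarrow Y
\]
such that $C$ becomes contractible when each $Y_u$ is coned off. Forgetting the input $u$ is given by coning off $Y_u$. Moreover, for $T\in\Omega^c_{\le k}$, restriction identifies $\cK(T)$ with a union of components of $\Map(\Reg_{\le k}(T),\cS)$.
\end{lem}

\begin{proof}
Let $\El(T)\subseteq\Reg(T)$ consist of the regions $1_e=(\{e\};e)$ and $v_e=(\inp(e);e)$. The only strict relations among them are $1_e<v_e$ and $1_a<v_e$ for $a\in\inp(e)$. For a region $\sigma$, let $\El_\sigma$ be the set of elements of $\El(T)$ that are at most $\sigma$. In a gluing square, the set attached to the last corner is the union of the downward closed sets $\El_{(A;e)}$ and $\El_{(B;a)}$, whose intersection is $\{1_a\}$. Hence a functor that is left Kan extended from $\El(T)$ takes gluing squares to pushouts. Conversely, every region outside $\El(T)$ is glued from two regions with smaller sets $\El_\sigma$. By induction, a functor that takes gluing squares to pushouts is left Kan extended from $\El(T)$. This proves the last claim, since $\El(T)\subseteq\Reg_{\le k}(T)$ for $T\in\Omega^c_{\le k}$.

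A functor on $\El(T)$ consists of a space $Y_e$ and a cospan $\coprod_{a\in\inp(e)}Y_a\to C_e\leftarrow Y_e$ for each edge $e$. By downward induction on $e$, all the spaces $C(\varnothing;e)$ are contractible if and only if each $C_e$ becomes contractible when its inputs are coned off. This gives the Segal condition and the description of the operations. On linear trees, $\cK$ is a levelwise union of components of the complete Segal space of cospans \cite[Section 3]{Bar17}, and it contains the identities. It is therefore complete.
\end{proof}

\begin{con}\label{con:kappa}
A point $p\in\E_n(T)$ consists of a copy $D_e$ of $D^n$ for each edge and compatible embeddings $D_a\to D_e$ for $e\le a$. Put
\[
X_p(A;e)=D_e\setminus\bigcup_{a\in A}\operatorname{int}D_a.
\]
This is a functor on $\Reg(T)$, strictly natural in $T$. It takes gluing squares to unions of compact semialgebraic sets, which are homotopy pushouts, and $X_p(\varnothing;e)$ is a disk. As $p$ varies, radial projection exhibits $X_p(A;e)$ as a fiberwise deformation retract of the fiber bundle obtained by removing only the centers of the $D_a$. So these spaces form a fibration over $\E_n(T)$. The fibrations classify a map of operads
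\[
\kappa\colon\E_n\to\cK
\]
that takes the color to $X_p(\{e\};e)=S^{n-1}$.
\end{con}

\begin{lem}\label{lem:color}
Let $\cP$ be a reduced $k$-truncated operad with $k\ge2$, and let $f\colon\cP\to\cK^{\le k}$ take the color to $Y$. There is a map $\cP(2)\to Y$, natural in the pair $(\cP,f)$, which is an equivalence for $(\E_n^{\le k},\kappa)$.
\end{lem}

\begin{proof}
Let $e$ be the root of $T_{\{1,2\}}$. For $\mu\in\cP(2)$, the functor $C=f(\mu)$ gives maps
\[
\mathrm{pt}\simeq C(\varnothing;2)\to C(\{1\};e)\leftarrow C(\{e\};e)=Y.
\]
The second map is an equivalence, since every unary operation of $\cP$ is homotopic to the identity. We obtain a point of $Y$, depending naturally on $(\cP,f,\mu)$. For $\kappa$, this point is the position of the second disk in the complement of the first, which gives an equivalence $\E_n(2)\simeq S^{n-1}$.
\end{proof}

\subsection{Complements from Operations}

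Let $\cP$ be reduced and let $p\in\cP(T)$. We want to assign to a region $(A;e)$ the fiber of $\cP(A\sqcup x)\to\cP(A)$ over the operation determined by $p$. To make this assignment functorial, we attach a tree to each chain of regions.

\begin{con}
Let $\tau=(\tau_0\le\dots\le\tau_m)$ be a chain in $\Reg(T)$, with $\tau_i=(A_i;e_i)$. Let $S_\tau$ be the set consisting of symbols $\varepsilon_0,\dots,\varepsilon_m$ and of the pairs $(i,a)$ with $a\in A_i$. Define $\rho\colon S_\tau\to T$ and a height function $h$ by
\[
\rho(\varepsilon_i)=e_i,\quad\rho(i,a)=a,\qquad h(\varepsilon_i)=-1-i,\quad h(i,a)=i.
\]
Put $s\le s'$ if $\rho(s)\le\rho(s')$ and $h(s)\le h(s')$. Let $S_\tau^+$ be obtained from $S_\tau$ by adding an element $x$ that lies above all the $\varepsilon_i$ and is incomparable with all the $(i,a)$.
\end{con}

\begin{lem}\label{lem:trees}
\leavevmode
\begin{enumerate}
\item The maps $T\leftarrow S_\tau\to S_\tau^+$ form a diagram of closed trees, functorial in the simplex $\tau$ of the nerve of $\Reg(T)$. A morphism $f\colon T\to T'$ induces an isomorphism $(S^+_\tau,S_\tau)\cong(S^+_{f\tau},S_{f\tau})$.
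\item The inputs of $\varepsilon_0$ in $S_\tau$ are the pairs $(0,a)$ with $a\in A_0$.
\item If all the $\tau_i$ have arity at most $k$, then $S_\tau$ and $S_\tau^+$ belong to $\Omega^c_{\le k+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that $h(s)\ge h(s')$ excludes $\rho(s)<\rho(s')$. If $s'=\varepsilon_i$ and $s$ is $\varepsilon_l$ or $(l,a)$ with $l\le i$, then $\rho(s)\ge e_l\ge e_i$. In the remaining cases $s=(l,a)$, and $s'$ is $\varepsilon_i$ or $(i,a')$ with $i\le l$. Since $\tau_i\le\tau_l$, the edge $a$ is either incomparable with $e_i$ or is at least some element of $A_i$. In neither case can it lie strictly below $e_i$ or strictly below an element of $A_i$.

It follows that $s\le s'$ if and only if $\rho(s)$ and $\rho(s')$ are comparable and $h(s)\le h(s')$. In particular, two elements of $S_\tau$ are comparable exactly when their images are. Thus $S_\tau$ and $S_\tau^+$ are closed trees with root $\varepsilon_m$, and $\rho$ is a morphism. Morphisms of closed trees preserve and reflect comparability, so the order on $S_\tau$ is unchanged when $\tau$ is replaced by $f\tau$. A map $\theta\colon[m']\to[m]$ induces the morphism $S^+_{\tau\theta}\to S^+_\tau$ that fixes $x$ and applies $\theta$ to the indices. This proves (1).

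Suppose that $(l,a)$ lies above $\varepsilon_i$, with $l>i$. Then $a$ is comparable with $e_i$, so $\tau_i\le\tau_l$ shows that $(l,a)$ lies above an element of height $i$. Consequently the inputs of $\varepsilon_i$ are $\varepsilon_{i-1}$ (if $i>0$) and some elements of height $i$. Applying the same observation to $\varepsilon_{i+1}$ shows that the inputs of $(i,a)$ have height $i+1$. This gives (2) and (3).
\end{proof}

\begin{prop}\label{prop:brane}
Let $k\ge1$. For each $\cP\in B\Aut(\E_n^{\le k+1})$ there is a map $\beta_\cP\colon\cP^{\le k}\to\cK^{\le k}$, natural in $\cP$. For $\cP=\E_n^{\le k+1}$, it is equivalent to $\kappa^{\le k}$.
\end{prop}

\begin{proof}
Let $\cP$ be any reduced $(k+1)$-truncated operad. For $T\in\Omega^c_{\le k}$, let $\Delta_T$ be the category of simplices of the nerve of $\Reg_{\le k}(T)$. For $\tau\in\Delta_T$, Lemma~\ref{lem:trees}(3) allows us to form
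\[
Z(T,\tau)=\cP(T)\times_{\cP(S_\tau)}\cP(S_\tau^+)\to\cP(T).
\]
By Lemma~\ref{lem:trees}(1), this is a contravariant functor of the pair $(T,\tau)$, and $Z(T',f\tau)$ is the base change of $Z(T,\tau)$ along $f^*\colon\cP(T')\to\cP(T)$. Taking fibers therefore gives a map
\[
\cP(T)\to\Map(\Delta_T^{\mathrm{op}},\cS),
\]
natural in $T$ and in equivalences of $\cP$.

By the Segal condition and Lemma~\ref{lem:trees}(2), the map $Z(T,\tau)\to\cP(T)$ is a base change of $\cP(A_0\sqcup x)\to\cP(A_0)$. Hence $Z(T,\tau)\to Z(T,\tau\theta)$ is an equivalence whenever $\theta(0)=0$. The initial vertex functor $\Delta_T^{\mathrm{op}}\to\Reg_{\le k}(T)$ is natural in $T$, and it is the localization at these morphisms (by the dual of \cite[Proposition 7.3.15]{Cis19}). Our map thus factors uniquely through a map of presheaves
\[
\beta_\cP\colon\cP^{\le k}\to\Map(\Reg_{\le k}(-),\cS).
\]

Now take $\cP=\E_n^{\le k+1}$. Recording the center of the disk $x$ defines a map
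\[
\E_n(S_\tau^+)\to\bigl\{(p,y):p\in\E_n(S_\tau),\ y\in X_p(\inp(\varepsilon_0);\varepsilon_0)\bigr\}
\]
over $\E_n(S_\tau)$, strictly natural in $(T,\tau)$. Both sides are products over the edges of $S_\tau$, and the map is the identity on all factors except that of $\varepsilon_0$. On that factor, taking centers identifies both sides, up to homotopy, with the space of configurations of $A_0\sqcup x$ in $\R^n$. So the map is an equivalence. By Construction~\ref{con:kappa}, it identifies $\beta_\cP$ with the restriction of $\kappa$.

In particular, for this $\cP$ the map $\beta_\cP$ lands in the components that form $\cK^{\le k}$ (Lemma~\ref{lem:K}). By naturality, the same holds for every equivalent $\cP$.
\end{proof}

\section{Layers and Lie Representations}

Throughout this section $n\ge5$. By Proposition~\ref{prop:end}, the map $\kappa$ factors through $\End_\cK^\red(S^{n-1})$. Let $\cG_n$ be the suboperad consisting of the components that it meets. This is a reduced operad with connected operation spaces, and we keep the name $\kappa$ for the map $\E_n\to\cG_n$.

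In 4.1 we compute the low homotopy groups of $\Phi_j\E_n$, and in 4.2 we compare them with those of $\Phi_j\cG_n$. In 4.3 we determine the primes at which the $j$-th layer can contribute.

\subsection{Wedges of Spheres}

Let $J=\{1,\dots,j\}$ with $j\ge2$, and put
\[
b=(j-1)(n-2),\qquad\text{so that}\qquad d_j=b+2j-3.
\]
As the base point of $\E_n(J)$, fix disjoint closed disks $D_r$, $r\in J$, in the interior of $D^n$. For $U\subseteq J$ put
\[
X_U=D^n\setminus\bigcup_{r\in U}\operatorname{int}D_r.
\]
This cube is equivalent to the cube $U\mapsto\bigvee_US^{n-1}$ with its collapse maps, so it is split. Let $x_r\in\pi_{n-1}X_J$ be the class of $\partial D_r$ with its standard orientation. For non-empty $U\subseteq J$, let
\[
\Lambda(U)\subseteq\pi_{|U|(n-2)+1}X_J
\]
be the subgroup generated by the iterated Whitehead products of the $x_r$, $r\in U$, in which each of these classes occurs exactly once. We write $\Lie_m$ for the multilinear part of the free Lie ring on $m$ generators, regarded as a $\Sigma_m$-module.

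\begin{lem}\label{lem:hilton}
\leavevmode
\begin{enumerate}
\item Let $\varnothing\ne U\subseteq U'\subseteq J$. For $t\le n-3$, composition gives an isomorphism
\[
\Lambda(U)\otimes\pi_t^s\cong\pi_{|U|(n-2)+1+t}\tfib_{V\subseteq U}X_{V\cup(U'\setminus U)}.
\]
\item With the action that permutes the $x_r$, we have $\Lambda(U)\cong\Lie_{|U|}\otimes\sgn^n$.
\item Define
\[
\delta\colon\bigoplus_{r\in J}\Lambda(J\setminus r)\to\Lambda(J),\qquad(a_r)\mapsto\sum_r[a_r,x_r].
\]
For each $r_0\in J$, the restriction of $\delta$ to the summands with $r\ne r_0$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
By Hilton's theorem \cite[Chapter XI]{Whi78}, the group $\pi_mX_{U'}$ is the direct sum of the groups $\pi_mS^{|w|(n-2)+1}$, where $w$ ranges over the basic products in the $x_r$, $r\in U'$, and $|w|$ is the length of $w$. By Lemma~\ref{lem:split}, the total fiber in (1) picks out those $w$ that contain every letter of $U$. Products of length greater than $|U|$ contribute only for $t\ge n-2$. The other spheres have dimension at least $n-1$, so for $t\le n-3$ their groups are stable and consist of suspensions. In particular, composition is bilinear. This proves (1).

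Whitehead products correspond, up to sign, to Samelson products of classes of degree $n-2$. These satisfy graded antisymmetry and the Jacobi identity. We obtain a surjection $\Lie_{|U|}\otimes\sgn^n\to\Lambda(U)$, and it is injective because the basic products are independent. This proves (2).

For $r_0\in U$, the left-normed brackets beginning with $x_{r_0}$ form a basis of $\Lambda(U)$. The map in (3) is a bijection on these bases.
\end{proof}

For $r\in J$, the fiber of $\E_n(U\sqcup r)\to\E_n(U)$ is $X_U$. Thus $\Phi_j\E_n\simeq\tfib_{U\subseteq J\setminus r}X_U$, and for each $r$ we obtain an isomorphism
\[
\varphi_r\colon\pi_{b+1+t}\Phi_j\E_n\to\Lambda(J\setminus r)\otimes\pi_t^s,\qquad t\le n-3.
\]
By Lemma~\ref{lem:split}, the groups $\pi_*\Phi_j\E_n$ are $\Sigma_j$-submodules of $\pi_*\E_n(J)$. Put $W_j=\pi_{b+1}\Phi_j\E_n$. This is a free abelian group, and composition gives equivariant isomorphisms
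\begin{equation}\label{eq:W}
W_j\otimes\pi_t^s\cong\pi_{b+1+t}\Phi_j\E_n,\qquad t\le n-3.
\end{equation}

\subsection{Self-maps of a Punctured Disk}

The following proposition is the main estimate of the paper.

\begin{prop}\label{prop:estimate}
For $j\ge2$, the map $\Phi_j\E_n\to\Phi_j\cG_n$ is $(j(n-2)-1)$-connected. Moreover, there is an exact sequence of $\Sigma_j$-modules
\[
0\to W_j\otimes\sgn^n\to\operatorname{Ind}_{\Sigma_{j-1}}^{\Sigma_j}\Lie_{j-1}\to\Lie_j\to0.
\]
\end{prop}

\begin{proof}
\emph{Step 1: reduction to self-maps.}
Let $\cA(U)$ be the space of self-maps of $X_U$ that fix the boundary pointwise, based at the identity. Every such map is an equivalence, because $X_U$ is simply connected and its homology is generated by the boundary. By Lemma~\ref{lem:K}, $\cA(U)$ is therefore the loop space of $\Mul_\cK((S^{n-1})_{u\in U};S^{n-1})$ at $X_U$. The forgetful maps $\cA(U)\to\cA(V)$ extend a self-map by the identity of the disks that are filled in.

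Proposition~\ref{prop:end} gives a fiber sequence of cubes
\[
\Omega\cG_n(U)\to\cA(U)\to\prod_{r\in U}\cA(\{r\}).
\]
The last cube has contractible total fiber since $j\ge2$. Hence $\Omega\Phi_j\cG_n\simeq\tfib\cA$.

\emph{Step 2: a fiber sequence.}
Choose arcs $\gamma_r$ in $X_J$ from a base point on $\partial D^n$ to $\partial D_r$, meeting one another only at the base point and meeting $\partial X_J$ only at their ends. Choose a small closed disk $D'$ in the interior of $X_J$, away from the arcs. Restriction to the arcs $\gamma_r$, $r\in U$, is a fibration from $\cA(U)$ to a product of path spaces, each equivalent to $\Omega X_U$. The inclusion
\[
\partial X_U\cup\bigcup_{r\in U}\gamma_r\subseteq X_U\setminus\operatorname{int}D'
\]
is a homology isomorphism of simply connected spaces. So the fiber is equivalent to the space of maps $D'\to X_U$ that agree with the inclusion on $\partial D'$. We obtain a fiber sequence of cubes
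\[
\Omega^nX_U\to\cA(U)\to\prod_{r\in U}\Omega X_U.
\]
Passing to total fibers gives a fiber sequence
\begin{equation}\label{eq:fib}
\Omega^n\tfib_{U\subseteq J}X_U\to\tfib\cA\to\prod_{r\in J}\Omega\tfib_{V\subseteq J\setminus r}X_{V\sqcup r}.
\end{equation}
By Lemma~\ref{lem:hilton}(1), for $t\le n-3$ its boundary map from degree $b+t$ to degree $b+t-1$ has the form
\[
\partial\colon\bigoplus_{r\in J}\Lambda(J\setminus r)\otimes\pi_t^s\to\Lambda(J)\otimes\pi_t^s.
\]

\emph{Step 3: the boundary map.}
We claim that $\partial=\pm\delta\otimes\mathrm{id}$. By Lemma~\ref{lem:split}, we may compute it at the vertex $U=J$. Up to homotopy, $X_J$ is obtained from $\partial X_J\cup\bigcup_r\gamma_r$ by attaching one $n$-cell along $x_0-\sum_rx_r$, where $x_0$ is the outer sphere. Thus $\cA(J)$ is the fiber of the map
\[
\prod_{r\in J}\Omega X_J\to\Omega^{n-1}X_J,\qquad(\omega_r)\mapsto x_0-\sum_r\omega_r\cdot x_r.
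\]
Here $\omega\mapsto\omega\cdot x_r$ is the connecting map of the evaluation fibration $\Map(S^{n-1},X_J)\to X_J$, based at $x_r$. On homotopy groups it is the Whitehead product with $x_r$, up to a sign that depends only on the degrees \cite{Whi46}. For a suspension class $\xi$ we have $[a\circ\xi,x_r]=\pm[a,x_r]\circ\Sigma^{n-2}\xi$. The claim follows.

By Lemma~\ref{lem:hilton}(3), the map $\delta\otimes\mathrm{id}$ is surjective, and its kernel projects isomorphically onto each summand. The long exact sequence of \eqref{eq:fib} now gives
\begin{equation}\label{eq:kernel}
\pi_{b+1+t}\Phi_j\cG_n\cong\ker(\delta\otimes\mathrm{id})\subseteq\bigoplus_{r\in J}\Lambda(J\setminus r)\otimes\pi_t^s,\qquad t\le n-4.
\end{equation}

\emph{Step 4: the effect of $\kappa$.}
Under \eqref{eq:kernel}, the $r$-th component of $\kappa_*$ can be read off from the composite
\[
\Omega X_{J\setminus r}\to\Omega\E_n(J)\to\cA(J)\to\Omega X_J\to\Omega X_{J\setminus r}.
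\]
The first map moves the disk $D_r$ while fixing the others. The second is the monodromy of the bundle of complements, and the third is restriction to $\gamma_r$.

Let $\omega$ be a loop of positions of $D_r$ in the interior of $X_{J\setminus r}$. Extend it to an isotopy $(f_s)_{s\in[0,1]}$ of $X_{J\setminus r}$ that fixes the boundary. The monodromy is $f_1|_{X_J}$. The paths $f_s\circ\gamma_r$ show that $f_1\circ\gamma_r$ is homotopic in $X_{J\setminus r}$ to $\gamma_r$ followed by $\omega$. By the parametrized isotopy extension theorem, this can be done in families. So the composite induces the identity on homotopy groups, and $\kappa_*=(\varphi_r)_{r\in J}$.

Each $\varphi_r$ is an isomorphism, and so is the projection from $\ker(\delta\otimes\mathrm{id})$ to the $r$-th summand. Hence $\kappa_*$ is an isomorphism in all degrees up to $b+n-3=j(n-2)-1$. Both total fibers are connected by Lemma~\ref{lem:split}. This proves the first assertion.

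For $t=0$ we have obtained an exact sequence
\[
0\to W_j\xrightarrow{(\varphi_r)}\bigoplus_{r\in J}\Lambda(J\setminus r)\xrightarrow{\delta}\Lambda(J)\to0.
\]
The map $\delta$ is equivariant by its formula. The map $\varphi_r$ writes an element of $W_j$ as a sum of Whitehead products of the classes $\alpha_{rs}\in\pi_{n-1}\E_n(J)$ in which disk $r$ moves around disk $s$. A permutation $\sigma$ takes $\alpha_{rs}$ to $\alpha_{\sigma r,\sigma s}$, so $(\varphi_r)$ is equivariant too. Tensoring with $\sgn^n$ and using Lemma~\ref{lem:hilton}(2) gives the second assertion.
\end{proof}

\begin{cor}\label{cor:approx}
For $k\ge2$ and $n>2k$, the map $\kappa_*\colon\Map_k(\E_n)\to\Map_k(\cG_n)$ is $(n-2k)$-connected.
\end{cor}

\begin{proof}
This map is a composite of base changes of the maps $g_j(\kappa)$ with $2\le j\le k$. By Corollary~\ref{cor:gap} and Proposition~\ref{prop:estimate}, the connectivity of $g_j(\kappa)$ is at least $j(n-2)-1-d_j=n-2j$.
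\end{proof}

\subsection{Prime Powers}

\begin{thm}[{\cite{AM99}; see also \cite{AK98,AD01}}]\label{thm:AM}
Let $j\ge2$. The groups $H_*(\Sigma_j;\Lie_j)$ vanish if $j$ is not a prime power, and they are $p$-primary torsion groups if $j$ is a power of the prime $p$.
\end{thm}

Up to a shift, these are the homology groups of the spectrum that forms the $j$-th Goodwillie layer of the identity at an odd sphere. The theorem appears in that form in \cite{AM99}.

Let $q$ be a prime. Localization of simply connected spaces preserves finite products. Inverting $q$ in each $\E_n(T)$ therefore gives a map of reduced operads $\ell\colon\E_n\to\E_n[1/q]$.

\begin{prop}\label{prop:primes}
Let $j\ge3$ and $n\ge2j-1$.
\begin{enumerate}
\item If neither $j$ nor $j-1$ is a power of a prime different from $q$, then the map $\Map_j(\E_n[1/q])\to\Map_{j-1}(\E_n[1/q])$ is $(n-2j+1)$-connected.
\item If neither $j$ nor $j-1$ is a power of $q$, then $g_j(\ell)$ is $(n-2j+1)$-connected.
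\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ be a $\Z[1/q]$-module in case (1), and a $q$-primary torsion group in case (2), with trivial action of $\Sigma_j$. In both cases, any prime of which $j$ or $j-1$ is a power acts invertibly on $N$. Theorem~\ref{thm:AM}, Shapiro's lemma and the exact sequence of Proposition~\ref{prop:estimate} then give
\begin{equation}\label{eq:vanish}
H_*(\Sigma_j;W_j\otimes\sgn^n\otimes N)=0.
\end{equation}

The map in (1) is $g_j$ of the map from $\E_n[1/q]$ to the terminal operad. So Corollary~\ref{cor:gap} applies in both cases, with fiber $\Psi=\Phi_j(\E_n[1/q])$ or $\Psi=\Phi_j(\ell)$ respectively. Lemma~\ref{lem:split} shows that $\pi_*\Phi_j(\E_n[1/q])=(\pi_*\Phi_j\E_n)[1/q]$. By \eqref{eq:W}, the space $\Psi$ is $(b-1)$-connected, and for $m\le b+n-3$ the module $\pi_m\Psi$ is an extension of modules $W_j\otimes N$ with $N$ as above. The source and target of the map displayed in the proof of Corollary~\ref{cor:gap} are simply connected here. Hence the local systems $\pi_m\Psi$ on $F_j$ are those defined by these $\Sigma_j$-modules, for every fiber of $g_j$.

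By obstruction theory, the space of sections is $(n-2j)$-connected provided that
\[
H^{m-i}(F_j,\partial F_j;\pi_m\Psi)=0\qquad\text{for all }m\text{ and all }-1\le i\le n-2j.
\]
Such a group can be non-zero only if $b\le m\le d_j+i\le b+n-3$. The orientation character of $F_j$ is $\sgn^n$. Poincar\'e--Lefschetz duality thus identifies the group with
\[
H_s(F_j;\pi_m\Psi\otimes\sgn^n),\qquad s=d_j-m+i\le n-3.
\]
Since $\FM_n(j)$ is $(n-2)$-connected, this is the homology of $\Sigma_j$ with the same coefficients. It vanishes by \eqref{eq:vanish}.
\end{proof}

\section{The Stable Automorphisms of the Little Disks Operads}

We prove the two parts of Theorem~\ref{thm:intro-range} in 5.1 and 5.2, and we deduce Theorem~\ref{thm:intro-stable} from the second. In 5.3 we apply the results to bundles of operads.

\subsection{The Factorization Theorem}

Consider the $\infty$-groupoid of pairs $(\cP,f)$, where $\cP$ is a reduced $k$-truncated operad and $f\colon\cP\to\cK^{\le k}$ is a map. Let $B_{n,k}$ be the component of $(\E_n^{\le k},\kappa)$.

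\begin{thm}\label{thm:factor}
Let $k\ge2$ and $n>2k$. The restriction map factors as
\[
B\Aut(\E_n^{\le k+1})\to B_{n,k}\to B\Aut(\E_n^{\le k}),
\]
and the composite of the second map with $\bin$ is $(n-2k+1)$-connected.
\end{thm}

\begin{proof}
The first map is $\cP\mapsto(\cP^{\le k},\beta_\cP)$, which lands in $B_{n,k}$ by Proposition~\ref{prop:brane}. The second map forgets $f$.

By Lemma~\ref{lem:color}, the composite $B_{n,k}\to BG(n)$ is homotopic to the map that takes $(\cP,f)$ to the image of the color under $f$. By Proposition~\ref{prop:end}, the fiber of $\Omega B_{n,k}\to G(n)$ over the identity is therefore the group of automorphisms of $\E_n^{\le k}$ over $\End_\cK^\red(S^{n-1})^{\le k}$, or equivalently over $\cG_n^{\le k}$. This group consists of the invertible components of the fiber of
\[
\kappa_*\colon\Map_k(\E_n)\to\Map_k(\cG_n)
\]
over $\kappa$. By Corollary~\ref{cor:approx}, that fiber is $(n-2k-1)$-connected. In particular it is connected, so all of its points are invertible.

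Finally, a reflection of $\R^n$ acts on $\E_n^{\le k+1}$ and has degree $-1$ on $\E_n(2)$. So $\Omega B_{n,k}\to G(n)$ is surjective on components, and hence it is $(n-2k)$-connected.
\end{proof}

\begin{cor}\label{cor:dies}
Let $k\ge2$ and $0\le i<n-2k$. The map $\pi_i\Aut(\E_n^{\le k})\to\pi_iG(n)$ is split surjective. An element of $\pi_i\Aut(\E_n^{\le k+1})$ that is trivial in $\pi_iG(n)$ is already trivial in $\pi_i\Aut(\E_n^{\le k})$.
\end{cor}

\begin{proof}
Both statements follow from the factorization, because $\pi_i\Omega B_{n,k}\to\pi_i G(n)$ is an isomorphism.
\end{proof}

\begin{example}
By Theorem~\ref{thm:GW}, $\Aut(\E_n^{\le2})$ is the group of self-equivalences of $S^{n-1}$ that are equivariant for the antipodal action. Becker and Schultz \cite{BS74} identified its homotopy groups in positive degrees, for large $n$, with $\pi_*^s(\R P^\infty_+)$, and the forgetful map with the transfer. For $k=2$, the splitting in Corollary~\ref{cor:dies} is thus the Kahn--Priddy theorem at the prime $2$ \cite{KP72}. Since $\pi_1^s(\R P^\infty_+)$ has order $4$, the example also shows that the hypothesis on $k$ in the next theorem cannot simply be dropped.
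\end{example}

\subsection{Arities that are not Prime Powers}

\begin{thm}\label{thm:range}
Suppose that $k\ge2$ is not a prime power and that $n>2k$. Then
\[
\bin\colon B\Aut(\E_n^{\le k})\to BG(n)
\]
is $(n-2k+1)$-connected.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:factor}, the map $\pi_i\Aut(\E_n^{\le k})\to\pi_iG(n)$ is surjective for $i\le n-2k$. Let $0\le i<n-2k$ and let $\phi$ lie in its kernel. We show that $\phi$ extends to arity $k+1$.

As $k\ge6$, the numbers $k-1$ and $k+1$ are not powers of the same prime. We can therefore choose a prime $q$ such that $k+1$ is not a power of $q$, and $k-1$ is not a power of any prime other than $q$. Put $\E'=\E_n[1/q]$. We base all mapping spaces at the identity or at $\ell\colon\E_n\to\E'$.

By Corollary~\ref{cor:dies} with $k-1$ in place of $k$, the restriction of $\phi$ to arities at most $k-1$ is trivial. By Proposition~\ref{prop:primes}(1) with $j=k$, the map $\pi_i\Map_k(\E')\to\pi_i\Map_{k-1}(\E')$ is injective. Hence $\ell\circ\phi$ is trivial in $\pi_i\Map_k(\E')$. It follows that $\phi$ lifts to
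\[
\pi_i\bigl(\Map_{k+1}(\E')\times_{\Map_k(\E')}\Map_k(\E_n)\bigr).
\]
By Proposition~\ref{prop:primes}(2) with $j=k+1$, the map $g_{k+1}(\ell)$ is $(n-2k-1)$-connected. So $\phi$ lifts further to an element $\psi\in\pi_i\Map_{k+1}(\E_n)$.

If $i=0$, we must check that $\psi$ is invertible in arity $k+1$. The ring $H^*(\E_n(k+1);\Z)$ is generated by classes pulled back along the forgetful maps to arity $2$, where $\psi$ is an equivalence. Thus $\psi$ is surjective on this cohomology, and hence bijective, as the cohomology is a finitely generated abelian group. Since $\E_n(k+1)$ is simply connected and of finite type, $\psi$ is an equivalence.

So $\psi$ lies in $\pi_i\Aut(\E_n^{\le k+1})$, and it is trivial in $\pi_iG(n)$. By Corollary~\ref{cor:dies}, its restriction $\phi$ is trivial.
\end{proof}

Theorems~\ref{thm:factor} and~\ref{thm:range} together prove Theorem~\ref{thm:intro-range}.

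\begin{proof}[Proof of Theorem~\ref{thm:intro-stable}]
By Lemma~\ref{lem:join}, the maps $\bin$ induce a map from $\colim_nB\Aut(\E_n^{\le2})$ to $BG$, and hence compatible maps from all stages of the tower. If $k$ is not a prime power, the connectivity in Theorem~\ref{thm:range} tends to infinity with $n$. So $\colim_nB\Aut(\E_n^{\le k})\to BG$ is an equivalence. Such $k$ are cofinal, which gives the statement about the limit.
\end{proof}

Theorem~\ref{thm:range} and Lemma~\ref{lem:join} also give an analogue of the Freudenthal suspension theorem.

\begin{cor}
If $k\ge2$ is not a prime power, then tensoring with $\E_1$ induces an isomorphism
\[
\pi_i\Aut(\E_n^{\le k})\to\pi_i\Aut(\E_{n+1}^{\le k})\qquad\text{for }0\le i<n-2k.
\]
\end{cor}

\subsection{Bundles of Operads}

A \emph{bundle of $\E_n$-operads} over a space $X$ is a map $X\to B\Aut(\E_n)$, and similarly for $\E_n^{\le k}$. Its binary operations form an $S^{n-1}$-fibration over $X$. A vector bundle of rank $n$, or more generally a bundle with fiber $\R^n$, determines a bundle of $\E_n$-operads whose binary operations form its underlying spherical fibration \cite{BW18,KK24b}.

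\begin{cor}\label{cor:bundles}
Let $k\ge2$ and $n>2k$, and let $X$ be a CW complex of dimension at most $n-2k$.
\begin{enumerate}
\item Every $S^{n-1}$-fibration over $X$ is the fibration of binary operations of a bundle of $\E_n^{\le k}$-operads.
\item Two bundles of $\E_n$-operads over $X$ have equivalent $k$-truncations if and only if their spherical fibrations are equivalent.
\item In degrees at most $n-2k$, a cohomology class of $BO(n)$ or $B\Top(n)$ with constant coefficients extends to $B\Aut(\E_n^{\le k})$ if and only if it extends to $BG(n)$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:factor}, the map $B_{n,k}\to BG(n)$ induces a bijection on homotopy classes of maps from $X$, and an isomorphism on cohomology in degrees at most $n-2k$. All three statements follow from the sequence
\[
B\Aut(\E_n)\to B_{n,k}\to B\Aut(\E_n^{\le k})\to BG(n).\qedhere
\]
\end{proof}

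\begin{example}
Let $n\ge2k+4$. The vector bundle over $S^4$ classified by $m\in\pi_3O(n)\cong\Z$ has a trivial bundle of $k$-truncated little disks operads if and only if $24$ divides $m$. In the other direction, $\pi_3BG(n)\cong\Z/2$ while $\pi_3B\Top(n)=0$. So there is a bundle of $\E_n^{\le k}$-operads over $S^3$ that comes from no bundle with fiber $\R^n$.
\end{example}

Finally, we can measure the difference between homeomorphisms and operadic symmetries.

\begin{cor}
Suppose that $k\ge2$ is not a prime power and that $0<i<n-2k$. Then the $i$-th homotopy group of the fiber of $B\Top(n)\to B\Aut(\E_n^{\le k})$ is the surgery obstruction group $L_i(\Z)$. That is, it is $\Z$, $0$, $\Z/2$ or $0$ according as $i\equiv0$, $1$, $2$ or $3$ modulo $4$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:range}, the map from this fiber to $G(n)/\Top(n)$ is $(n-2k)$-connected. The map $G(n)/\Top(n)\to G/\Top$ is $(n-2)$-connected, and $\pi_i(G/\Top)\cong L_i(\Z)$ for $i>0$ \cite[Essay V]{KS77}.
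\end{proof}

\end{document}
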